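\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\db}{\bar\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}

\allowdisplaybreaks

\begin{document}

\title{On Bertini's theorem for symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sharp asymptotic formula is proved for the probability that a random section in the lowest spectral subspace of the renormalized Bochner Laplacian cuts out a symplectic hypersurface. On an almost K\"ahler manifold of dimension $2n$, this probability for the $p$th power of the prequantum line bundle is $\exp(-(I+o(1))p^{n-2})$, where $I$ is an explicit integral comparable to $\int|N|^4$ and $N$ is the Nijenhuis tensor. The order $p^{n-2}$ is the same for a general class of Gaussian approximately holomorphic sections. As an application, the failure of the adjunction formula for a random curve in a symplectic four-manifold is shown to obey a Poisson law with an explicit mean.
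\end{abstract}


\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is the zero set of a typical almost holomorphic section on a symplectic manifold, and the question of whether it is a symplectic submanifold. Let $(X,\omega)$ be a compact connected symplectic manifold of dimension $2n$, $n\geq2$. Let $L$ be a Hermitian line bundle on $X$ with a Hermitian connection whose curvature satisfies $\frac{i}{2\pi}R^L=\omega$. Fix an almost complex structure $J$ compatible with $\omega$. Put $g=\omega(\cdot,J\cdot)$, and write $dv_X$ for the volume form of $g$.

The renormalized Bochner Laplacian of Guillemin and Uribe \cite{GU} acts on sections of $L^p$ by
\[
\Delta_p=\nabla^*\nabla-2\pi np .
\]
For some $C_L>0$, its spectrum lies in $[-C_L,C_L]\cup[4\pi p-C_L,+\infty)$, see \cite{GU,MM}. The spectral subspace $\cH_p$ of the interval $[-C_L,C_L]$ is the symplectic substitute for the space of holomorphic sections. The kernel $P_p(x,y)$ of the orthogonal projection onto $\cH_p$ is the generalized Bergman kernel.

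For a smooth section $s$ of $L^p$, let $Z_s$ be its zero set and let $\nabla s=\partial s+\db s$ be the decomposition into types. We call $s$ \emph{symplectic} if
\[
|\db s|<|\partial s|\quad\text{at every point of }Z_s .
\]
In a local trivialization, $i\,ds\wedge d\bar s\wedge\omega^{n-1}$ is a positive multiple of $(|\partial s|^2-|\db s|^2)\omega^n$ along $Z_s$. So this condition says exactly that $s$ vanishes transversally and that $Z_s$, with its natural orientation, is a symplectic submanifold.

We give $\cH_p$ the standard Gaussian measure $\PP$. Equivalently, we use the normalized Fubini--Study volume on its projectivization. If $J$ is integrable and $p$ is large, then almost every $s\in\cH_p$ is symplectic, by Bertini's theorem. Our aim is to find what replaces this statement for an arbitrary $J$.

The answer depends on the Nijenhuis tensor. Let $e_1,Je_1,\dots,e_n,Je_n$ be a local orthonormal frame and $V_j=\frac12(e_j-iJe_j)$. Put
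\[
[\bar V_j,\bar V_k]^{(1,0)}=\sum_lN^l_{jk}V_l,\qquad |N|^2=\sum_{j<k}\sum_l|N^l_{jk}|^2 .
\]
For a symmetric complex $n\times n$ matrix $Q$ and $b\in\C^n$, consider the set
\[
\Omega(Q,b)=\left\{\tfrac12Qw\cdot w+b\cdot\bar w\ :\ w\in\C^n,\ |Qw|\leq|b|\right\}\subset\C ,
\]
where the dot is the complex bilinear product. For $x\in X$, define $\beta_x(Q)\in\C^n$ by
\begin{equation}\label{e:beta}
\beta_x(Q)_k=\frac13\sum_{j,l}N^l_{kj}(x)Q_{jl}.
\end{equation}
A random symmetric matrix $Q$ is called standard if its entries $Q_{jk}$, $j\leq k$, are independent centered complex Gaussian variables with $\EE|Q_{jk}|^2=1+\delta_{jk}$. With such a $Q$, set
\[
\nu(x)=\pi^{-3}\,\EE\left[|\det Q|^2\operatorname{area}\Omega(Q,\beta_x(Q))\right].
\]
This number does not depend on the frame. Our main theorem reads as follows.

\begin{thm}\label{t:main}
We have
\[
\lim_{p\to\infty}p^{2-n}\log\PP\{s\in\cH_p: s\text{ is symplectic}\}=-\int_X\nu\,dv_X .
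\]
There are $c_n,C_n>0$, depending only on $n$, such that $c_n|N|^4\leq\nu\leq C_n|N|^4$. If $n=2$, then $\nu=c_*|N|^4$ with a universal constant $c_*>0$.
\end{thm}

Suppose that $J$ is not integrable. In dimension four the probability tends to
\[
\exp\left(-c_*\int_X|N|^4dv_X\right),
\]
which lies strictly between $0$ and $1$. In dimension six and higher it is exponentially small, so a typical section does not define a symplectic hypersurface. In all cases it is positive for large $p$. Thus the theorem contains Donaldson's theorem \cite{Don} on the existence of symplectic hypersurfaces, which is not used in the proof.

One may hope to do better with another space of sections. We show that this is impossible within a wide class. Put
\[
t=(\pi p)^{-1/2},\qquad g_t=t^{-2}g .
\]
From now on, distances, balls and norms of derivatives refer to $g_t$, while $N$ and $dv_X$ still refer to $g$. By \emph{normal coordinates at $x$} we mean the geodesic coordinates $z\in\C^n$ of $g_t$ given by a unitary frame at $x$, together with a unitary trivialization of $L^p$ by parallel transport along rays.

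\begin{defn}\label{d:ens}
Let $\Psi_p(x,y)\in L^p_x\otimes(L^p_y)^*$ be smooth kernels. Let $\xi$ be the complex Gaussian white noise on $L^2(X,L^p)$, taken with the volume form of $g_t$. The sequence of random sections $s=\Psi_p\xi$ is an \emph{approximately holomorphic ensemble} if it has the following two properties.
\begin{description}
\item[(i)] For any $k$ and $A$ there is $C>0$, independent of $p,x,y$, such that
\[
|\nabla_x^k\Psi_p(x,y)|+t^{-1}|\nabla^k_x\db_x\Psi_p(x,y)|\leq C(1+d(x,y))^{-A}.
\]
\item[(ii)] In normal coordinates at $x$, the covariance $\EE\,s(z)\overline{s(z')}$ tends to
\[
\mathcal P(z,z')=\exp\left(z\cdot\bar z'-\tfrac12|z|^2-\tfrac12|z'|^2\right),
\]
locally uniformly in $z,z'$ and uniformly in $x$.
\end{description}
\end{defn}

Up to a constant factor, the random element of $\cH_p$ is such an ensemble (Proposition~\ref{p:ens}). Another example is obtained by taking for $\Psi_p(\cdot,y)$ a cut-off Gaussian peak section at $y$, as in \cite{Don}.

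\begin{thm}\label{t:general}
For every approximately holomorphic ensemble, the sequence
\[
-p^{2-n}\log\PP\{s\text{ is symplectic}\}
\]
is bounded for large $p$, and its lower limit is at least $c_n\int_X|N|^4dv_X$.
\end{thm}

In dimension four the Nijenhuis tensor also affects the topology of $Z_s$. For large $p$ and almost every $s\in\cH_p$, the set $Z_s$ is a smooth oriented surface, by Sard's theorem. The integer
\[
h_p(s)=\tfrac12\left(p\,c_1(X)\cdot[\omega]-p^2[\omega]^2-\chi(Z_s)\right)
\]
measures the failure of the adjunction formula. It vanishes when $s$ is symplectic.

\begin{thm}\label{t:four}
Let $n=2$. As $p\to\infty$, the random variable $h_p$ on $\cH_p$ converges in law to a Poisson variable with mean
\[
\frac{50}{81\pi^2}\int_X|N|^4dv_X .
\]
\end{thm}

Donaldson \cite{Don} found symplectic sections by a sequence of local perturbations which make $|\partial s|$ uniformly large on $Z_s$. Auroux \cite{Aur} extended this construction to vector bundles and to families. Linear spaces of almost holomorphic sections were shown to give Kodaira embeddings by Borthwick and Uribe \cite{BU}, by Shiffman and Zelditch \cite{SZ} and, for $\cH_p$, by Ma and Marinescu \cite{MM}. The study of random almost holomorphic sections was begun in \cite{SZ2,BSZ}. There it was shown that their local statistics have the same scaling limit as in the K\"ahler case. That limit does not depend on $N$, and it does not decide whether $Z_s$ is symplectic. As far as we know, the behavior of this probability has not been determined before in any non-integrable case.

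The exponent in Theorem~\ref{t:main} arises as follows. A random section of unit variance has about $p^n$ points where $\partial s=0$. Near such a point, $\db s$ is approximately $t\beta_x(Q)$, where $Q$ is the Hessian of $s$. This term destroys the symplectic condition only if the value of $s$ falls in the region $-t^2\Omega(Q,\beta_x(Q))$, whose area is of order $p^{-2}$. We prove that these rare events behave as independent ones, even when their expected number is a power of $p$.

The analytic input is the full off-diagonal expansion of $P_p$ established by Kordyukov \cite{K} (see also \cite{KMM}). It allows us to replace $s$ by a section with a short range of dependence. Such truncations of a white noise representation are familiar from the percolation of Gaussian fields \cite{MV}. The lower bound for the probability then comes from the Lov\'asz local lemma. We count critical points by the Kac--Rice formula, as in \cite{DSZ}. Rare near-degeneracies in the holomorphic setting, namely close pairs of zeros, are studied in \cite{FY}. The local model behind Theorem~\ref{t:four} is the well-known wrinkling of a Lefschetz singularity, see \cite{Lek}.

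The plan of the paper is the following. In \S\ref{s:scaling} we rescale the problem and compute the limit of $t^{-1}\db s$. In \S\ref{s:model} we describe a section near a point where it almost has a singular zero. In \S\ref{s:prob} we estimate the probabilities of such points. Theorems~\ref{t:main} and~\ref{t:general} are proved in \S\ref{s:proofs}, and Theorem~\ref{t:four} in \S\ref{s:four}.

\section{Rescaling and the scaling limit}\label{s:scaling}

In this section we derive the properties of the covariance which will be needed later. All estimates hold for large $p$ and are uniform with respect to the points of $X$.

Near a given point, choose the frame $V_j$ with derivatives bounded in the metric $g$. Write $\nabla_j$ and $\nabla_{\bar j}$ for the covariant derivatives along $tV_j$ and $t\bar V_j$. The curvature of $L^p$ has type $(1,1)$, so
\begin{equation}\label{e:comm}
\begin{gathered}
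{}[\nabla_j,\nabla_{\bar k}]=\delta_{jk}+O(t)\nabla,\qquad[\nabla_j,\nabla_k]=O(t)\nabla,\\
[\nabla_{\bar j},\nabla_{\bar k}]=t\sum_lN^l_{jk}\nabla_l+O(t)\db .
\end{gathered}
\end{equation}
In normal coordinates, $\nabla_j$ and $\nabla_{\bar j}$ differ from the model operators
\begin{equation}\label{e:flat}
\frac{\partial}{\partial z_j}-\frac{\bar z_j}2,\qquad\frac{\partial}{\partial\bar z_j}+\frac{z_j}2
\end{equation}
by $t$ times first order operators whose coefficients, and all their derivatives, are polynomially bounded in $z$.

\begin{prop}\label{p:ens}
The kernels $\Psi_p=\pi^{-n/2}p^{-n}P_p$ define an approximately holomorphic ensemble. The corresponding section $s$ is a constant multiple of the standard Gaussian element of $\cH_p$.
\end{prop}

\begin{proof}
With respect to the volume form of $g_t$, the projection onto $\cH_p$ has kernel $(\pi p)^{-n}P_p$. This gives the second assertion, and shows that the covariance of $s$ is $p^{-n}P_p$.

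We use the leading term of \cite[Theorem 1]{K}. In our coordinates it states that there is $\varepsilon>0$ such that, for every multi-index $\alpha$ and $|z|,|z'|<\varepsilon/t$,
\[
\left|\partial^\alpha_{z,z'}\left(p^{-n}P_p(z,z')-\mathcal P(z,z')\right)\right|\leq Ct(1+|z|+|z'|)^Me^{-c|z-z'|}+O(t^\infty).
\]
Here $\partial^\alpha$ is any real derivative, the constants depend on $\alpha$, and the volume factors of \cite{K} have been absorbed in the remainder. For $d(x,y)\geq\varepsilon/t$, the kernel $P_p(x,y)$ and its derivatives are $O(t^\infty)$, see \cite{MM}.

Property (ii) is immediate. For (i), take normal coordinates at $y$ and put $z'=0$. The second operator in \eqref{e:flat} annihilates $\mathcal P(z,0)$, which gives the extra factor $t$ for $\db_x\Psi_p$. The terms $O(t^\infty)$ are harmless, because the diameter of $X$ is $O(1/t)$.
\end{proof}

In the rest of this section, and in \S\ref{s:prob}, $s$ is an arbitrary approximately holomorphic ensemble. For a smooth section $\sigma$ and $r>0$, put
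\[
M_r(x)=1+\sup_{B(x,r)}\Big(\sum_{k\leq3}|\nabla^k\sigma|+t^{-1}\sum_{k\leq1}|\nabla^k\db\sigma|\Big).
\]
By (i), all covariant derivatives of $s$ and of $t^{-1}\db s$ have bounded variance. Their covariances at two points $x,y$ tend to zero as $d(x,y)\to\infty$, uniformly in $p$. By the Sobolev embedding theorem, for $\sigma=s$ all moments of $M_r(x)$ are bounded.

We will often use Gaussian regression. Let $\zeta=(\zeta_i)$ consist of a fixed number of values of $s$ and $\nabla_js$, and assume that its covariance matrix is bounded below. Then
\begin{equation}\label{e:regr}
s=s^\perp+\sum_i\zeta_i\kappa_i,
\end{equation}
where $s^\perp$ is independent of $\zeta$ and the sections $\kappa_i$ are deterministic. By the Cauchy--Schwarz inequality, the quantities $M_r$ of the $\kappa_i$ are bounded. Hence those of $s^\perp$ have bounded moments.

\begin{prop}\label{p:limit}
Put $a_k=t^{-1}\nabla_{\bar k}s$. Every sequence of pairs $(p,x_p)$ with $p\to\infty$ has a subsequence along which $x_p\to x$, the frames converge, and $(s,a)$, written in normal coordinates at $x_p$, converges in law in $C^\infty(\C^n)$. The limit $(f,a)$ is Gaussian, the covariances converge, and the following holds, with $\nabla_j,\nabla_{\bar j}$ now denoting the operators \eqref{e:flat}.
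\begin{description}
\item[(a)] We have $f=e^{-|z|^2/2}\sum_\alpha\zeta_\alpha z^\alpha/\sqrt{\alpha!}$, with independent standard Gaussian coefficients $\zeta_\alpha$. At each point, $f$, the $\nabla_jf$ and the matrix $\nabla^2f=(\nabla_j\nabla_kf)$ are independent and standard.
\item[(b)] $\nabla_{\bar j}a_k-\nabla_{\bar k}a_j=\sum_lN^l_{jk}(x)\nabla_lf$.
\item[(c)] For the ensemble $\cH_p$, we have $a=\beta_x(\nabla^2f)$.
\end{description}
\end{prop}

\begin{proof}
The variance bounds give tightness, and they persist in the limit. Property (ii) identifies $f$. The second assertion of (a) is clear at $z=0$. It holds everywhere because the law of $f$ is invariant under magnetic translations. To get (b), apply the last relation in \eqref{e:comm} to $s$ and divide by $t$.

We turn to (c). Since $d\omega=0$, Stokes' formula gives $\|\partial s\|^2-\|\db s\|^2=2\pi np\|s\|^2$ in the metric $g$. That is, $\Delta_p=2\db^*\db$. Consequently,
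\[
\sum_j\nabla_ja_j=-\tfrac t4\Delta_ps+O(t)a .
\]
At any point, the variance of $\Delta_ps$ is at most $C_L^2$ times that of $s$. So $\sum_j\nabla_ja_j=0$ in the limit.

Let $\Box=-\sum_j\nabla_j\nabla_{\bar j}$. Apply $-\nabla_j$ to (b), sum over $j$, and use $[\nabla_j,\nabla_{\bar k}]=\delta_{jk}$. We obtain
\[
(\Box+1)a_k=\sum_{j,l}N^l_{kj}(x)\nabla_j\nabla_lf .
\]
Since $\Box f=0$ and $\Box\nabla_l=\nabla_l(\Box+1)$, we have $(\Box+1)\nabla_j\nabla_lf=3\nabla_j\nabla_lf$. Therefore $u=a_k-\beta_x(\nabla^2f)_k$ satisfies $(\Box+1)u=0$. Its covariant derivatives have bounded variance. Put $\theta=\exp(-(1+|z|^2)^{1/2})$. Integration by parts gives
\begin{align*}
0&=\operatorname{Re}\EE\int(\Box+1)u\cdot\theta^2\bar u\\
&=\EE\int\Big(\sum_j|\nabla_{\bar j}(\theta u)|^2+\big(\theta^2-\tfrac14|d\theta|^2\big)|u|^2\Big)\geq\frac34\,\EE\int\theta^2|u|^2 .
\end{align*}
Thus $u=0$.
\end{proof}

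For a section $\sigma$ and a point $x$, we define the \emph{mark} $m(x)=(\eta,Q,b)$ in normal coordinates at $x$ by
\[
\eta=t^{-2}\sigma(0),\qquad Q_{jk}=\frac{\partial^2\sigma}{\partial z_j\partial z_k}(0),\qquad b_k=t^{-1}\frac{\partial\sigma}{\partial\bar z_k}(0).
\]
It is well defined up to the action of $U(n)\times U(1)$. All sets and functions of marks used below are taken invariant under this group.

Let $\gamma_{p,x}$ be the law of $(Q,b)$ for $\sigma=s$, conditioned on $s(x)=0$ and $\partial s(x)=0$. By Proposition~\ref{p:limit}, these Gaussian laws have bounded covariances, and the law of $Q$ tends to the standard one. For the ensemble $\cH_p$, the law $\gamma_{p,x}$ tends to the law $\gamma_x$ of $(Q,\beta_x(Q))$ with standard $Q$. Both limits are uniform in $x$.

For a general ensemble, the term $\beta_x(Q)$ is still present on average.

\begin{lem}\label{l:average}
Let $G_p(x)=\EE_{\gamma_{p,x}}\big[b\cdot\overline{\beta_x(Q)}\big]$. For any $\psi\in C(X)$,
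\[
\lim_{p\to\infty}\int_X\psi G_p\,dv_X=\frac13\int_X\psi|N|^2dv_X .
\]
In particular, $\EE|\beta_x(Q)|^2=\frac13|N(x)|^2$ for standard $Q$.
\end{lem}

\begin{proof}
Consider a limit as in Proposition~\ref{p:limit}. By (a), conditioning on $f$ and the $\nabla_jf$ does not change covariances with $\nabla^2f$. So $G_p$ tends locally uniformly to
\[
G=\frac13\sum_{j,k,l}\overline{N^l_{kj}}\;\EE\big[a_k\overline{\nabla_j\nabla_lf}\,\big].
\]
Put $Y_j=\frac13\sum_{k,l}\overline{N^l_{kj}}\,\EE[a_k\overline{\nabla_lf}]$. These functions are bounded, uniformly over all limits. By the Leibniz rule, (b) and (a),
\[
G-\sum_j\frac{\partial Y_j}{\partial\bar z_j}=\frac13\sum_{j<k}\sum_l\overline{N^l_{jk}}\;\EE\big[(\nabla_{\bar j}a_k-\nabla_{\bar k}a_j)\overline{\nabla_lf}\,\big]=\frac13|N(x)|^2 .
\]
Hence, for each fixed $r$, the mean of $G_p$ over $B(x,r)$ differs from $\frac13|N(x)|^2$ by at most $C/r+o(1)$, uniformly in $x$. The first assertion follows by Fubini's theorem on letting $r\to\infty$. The second is the case of $\cH_p$.
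\end{proof}

The factor $\frac13$ in \eqref{e:beta} can be checked against a known result. Since $\Delta_p=2\db^*\db$, the spectral density of $\Delta_p$ on $\cH_p$ should be $4\EE|\beta_x(Q)|^2=\frac43|N|^2$. As $|\nabla J|_g^2=32|N|^2$, this agrees with the value $\frac1{24}|\nabla J|_g^2$ found in \cite{MM}.

\section{The local model}\label{s:model}

The results of this section are deterministic. Let $\cM$ be the space of triples $m=(\eta,Q,b)$ with $\det Q\neq0$, and put
\[
F_m(w)=\eta+\tfrac12Qw\cdot w+b\cdot\bar w,\qquad w\in\C^n .
\]
A zero of a function or a section will be called \emph{bad} if $|\partial|\leq|\db|$ there. For $F_m$ this inequality reads $|Qw|\leq|b|$. Let $\cB\subset\cM$ be the set of $m$ for which $F_m$ has a bad zero. Let $\cB^\circ$ be the set of $m$ for which $F_m$ has a zero with $|Qw|<|b|$.

A function is a submersion wherever $|\partial|\neq|\db|$. So a zero of the latter kind persists under $C^1$-small perturbations, and $\cB^\circ$ is open. The set $\cB$ is closed in $\cM$.

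Let $\Gamma$ be the set of centered complex Gaussian laws of $(Q,b)$ under which the law of $Q$ is nondegenerate. We topologize it by the covariance. To $\gamma\in\Gamma$ we attach the measure
\[
\mu_\gamma=\pi^{-3}|\det Q|^2\,d\eta\,d\gamma(Q,b)
\]
on $\cM$, where $d\eta$ is the Lebesgue measure on $\C$. Thus $\nu(x)=\mu_{\gamma_x}(\cB)$. We write $\mu_{p,x}$ for the measure attached to $\gamma_{p,x}$.

\begin{lem}\label{l:mu}
We have $\mu_\gamma(\cB)=\mu_\gamma(\cB^\circ)$, and this number is finite and continuous in $\gamma$. If $Q$ is standard under $\gamma$, then
\[
9c_n\big(\EE_\gamma|b|^2\big)^2\leq\mu_\gamma(\cB)\leq9C_n\big(\EE_\gamma|b|^2\big)^2
\]
with positive constants depending only on $n$.
\end{lem}

\begin{proof}
For fixed $(Q,b)$, the slice of $\cB$ is $-\Omega(Q,b)$. If $b\neq0$, it is the closure of the slice of $\cB^\circ$, which is a nonempty open semialgebraic set. So the two slices have the same positive area. If $b=0$, both have area zero.

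The set $\Omega(Q,b)$ lies in the disk of radius $\frac32\|Q^{-1}\||b|^2$ about $0$. Its area is upper semicontinuous in $(Q,b)$ because $\cB$ is closed, and lower semicontinuous because $\cB^\circ$ is open. Therefore $|\det Q|^2\operatorname{area}\Omega(Q,b)$ is continuous on $\{\det Q\neq0\}$, and it is at most $C\|Q\|^{2n-2}|b|^4$. This proves the first assertion.

We have $\Omega(Q,\lambda b)=\lambda^2\Omega(Q,b)$ for $\lambda>0$. So it remains to note that $\mu_\gamma(\cB)$ is positive and continuous on the compact set of laws with standard $Q$ and $\EE_\gamma|b|^2=1$.
\end{proof}

We now compare a section $\sigma$ with these models. For $\Lambda\geq1$, set
\[
\cC_\Lambda(\sigma)=\{x\in X:\partial\sigma(x)=0,\ M_1(x)<\Lambda\}.
\]
A point $y$ is called \emph{almost singular} if
\[
|\sigma(y)|\leq t^2,\qquad|\partial\sigma(y)|\leq|\db\sigma(y)|+t .
\]
A section $\sigma'$ is called \emph{close} to $\sigma$ if $\|\sigma'-\sigma\|_{C^1}\leq t^3$. For small $t$, every bad zero of such a $\sigma'$ is an almost singular point of $\sigma$.

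For each $p$, fix a cover of $X$ by closed unit balls whose centers form a $1$-separated set. There are $O(p^n)$ of them. We say that a ball with center $x_0$ is \emph{$\Lambda$-exceptional} for $\sigma$ if it contains an almost singular point $y$ and
\[
M_3(x_0)\geq\Lambda\quad\text{or}\quad|\det Q(y)|\leq1/\Lambda .
\]

\begin{lem}\label{l:model}
Fix $\Lambda\geq1$. The following statements hold for all $\sigma$ and all $\sigma'$ close to $\sigma$, once $t$ is sufficiently small in terms of the other fixed data.
\begin{description}
\item[(a)] Let $K\subset\cM$ be compact and $W>0$. There are $c,C>0$ such that any $x\in\cC_\Lambda(\sigma)$ with $m(x)\in K$ is the only zero of $\partial\sigma$ in $B(x,c)$, and, in normal coordinates at $x$,
\[
\big\|t^{-2}\sigma'(tw)-F_{m(x)}(w)\big\|_{C^1(|w|\leq W)}\leq Ct .
\]
\item[(b)] There are a compact set $K_\Lambda\subset\cM$ and a number $W_\Lambda$ with the following property. If $\sigma$ has no $\Lambda$-exceptional ball, then every bad zero of $\sigma'$ lies within distance $W_\Lambda t$ of a point $x\in\cC_\Lambda(\sigma)$ with $m(x)\in K_\Lambda$.
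\item[(c)] Let $K\subset\cB^\circ$ be compact. If some point of $\cC_\Lambda(\sigma)$ has its mark in $K$, then $\sigma'$ is not symplectic.
\item[(d)] Let $U$ be a neighborhood of $\cB\cap K_\Lambda$. If $\sigma$ has no $\Lambda$-exceptional ball and no point of $\cC_\Lambda(\sigma)$ has its mark in $U$, then $\sigma'$ is symplectic.
\end{description}
\end{lem}

\begin{proof}
Take normal coordinates at a point $y$. By \eqref{e:comm} and the definition of $M_1$, the second derivatives of $\sigma$ at $0$ which involve some $\partial/\partial\bar z_k$ are $O(tM_1(y)+|\sigma(y)|)$. Likewise, the real differential at $0$ of the map $\Phi=(\nabla_j\sigma)_j$ is
\begin{equation}\label{e:diff}
d\Phi(0)=Q(y)+O\big(tM_1(y)+|\sigma(y)|\big),
\end{equation}
where $Q(y)$ acts complex linearly. The $C^2$ norm of $\Phi$ on the unit ball is $O(M_1(y))$.

In (a), we have $\sigma(x)=O(t^2)$. The first claim follows from \eqref{e:diff} and the inverse function theorem. Taylor's formula gives
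\[
\sigma(z)=t^2\eta+t\,b\cdot\bar z+\tfrac12Qz\cdot z+O(t|z|^2+|z|^3),
\]
together with the corresponding formula for the first derivatives. Substituting $z=tw$ proves the second claim.

In (b), a bad zero $y$ of $\sigma'$ is almost singular for $\sigma$, and it lies in a ball which is not exceptional. So $M_2(y)<\Lambda$, $|\det Q(y)|>1/\Lambda$ and $\Phi(0)=O(t)$. By \eqref{e:diff} and the inverse function theorem, $\Phi$ vanishes at a point $x$ with $d(x,y)=O(t)$. Between $x$ and $y$ we have $\nabla\sigma=O(t)$, so $\sigma(x)=O(t^2)$. Also $M_1(x)<\Lambda$ and $|\det Q(x)|\geq1/(2\Lambda)$. Hence $m(x)$ lies in a compact set depending only on $\Lambda$.

In the coordinates $w$, the complex structure and the conformal class of the metric tend to the standard ones. On the zero set, $\nabla\sigma'$ is the ordinary differential. So (c) follows from (a), the persistence of the zeros defining $\cB^\circ$, and the compactness of $K$.

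If (d) failed for a sequence $t\to0$, then (b) would give marks in $K_\Lambda\setminus U$ and bad zeros with $|w|\leq W_\Lambda$. By (a), a limit point of these marks would belong to $\cB\cap K_\Lambda$. This is a contradiction.
\end{proof}

\section{Estimates for almost singular points}\label{s:prob}

We now take $\sigma=s$. First we show that exceptional balls are negligible on the scale $t^4$.

\begin{lem}\label{l:exc}
There is a function $\varepsilon(\Lambda)$, tending to $0$ as $\Lambda\to\infty$, such that for each $\Lambda$ and all sufficiently large $p$, any ball of the cover is $\Lambda$-exceptional with probability at most $\varepsilon(\Lambda)t^4$.
\end{lem}

\begin{proof}
Let $x_0$ be the center of the ball and $M=M_3(x_0)$. In this proof $C$ does not depend on $\Lambda$.

Suppose that the ball is exceptional, and let $y$ be the corresponding almost singular point. Then $|\nabla s(y)|\leq CtM$. For small $t$, every $z\in B(y,t)$ satisfies
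\begin{equation}\label{e:near}
\begin{gathered}
|s(z)|\leq Ct^2M,\qquad|\partial s(z)|\leq CtM,\\
M\geq\Lambda\quad\text{or}\quad|\det Q(z)|\leq2/\Lambda .
\end{gathered}
\end{equation}
So the set of $z\in B(x_0,2)$ satisfying \eqref{e:near} has $g_t$-volume at least $t^{2n}/C$. By Markov's inequality and Fubini's theorem, it suffices to bound the probability of \eqref{e:near} at a fixed $z$ by $t^{2n+4}$ times a quantity which tends to $0$ as $\Lambda\to\infty$.

Apply \eqref{e:regr} with $\zeta=(s(z),\partial s(z))\in\C^{n+1}$, whose covariance tends to the identity. Let $M^\perp$ and $Q^\perp$ be the quantities $M$ and $Q(z)$ for $s^\perp$. Under \eqref{e:near},
\[
|M-M^\perp|+\|Q(z)-Q^\perp\|\leq C|\zeta|\leq CtM .
\]
Hence, for small $t$, \eqref{e:near} implies that $|s(z)|\leq Ct^2M^\perp$, that $|\partial s(z)|\leq CtM^\perp$, and that the event
\[
E=\{M^\perp\geq\Lambda/2\}\cup\{|\det Q^\perp|\leq3/\Lambda\}
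\]
occurs. The vector $\zeta$ has bounded density and is independent of $s^\perp$. So the probability of \eqref{e:near} is at most
\[
Ct^{2n+4}\,\EE\big[(M^\perp)^{2n+2}1_E\big]\leq Ct^{2n+4}\,\PP(E)^{1/2}.
\]
The moments of $M^\perp$ are bounded, and $Q^\perp$ is uniformly nondegenerate. Therefore $\PP(E)\to0$ as $\Lambda\to\infty$, uniformly in $p$ and $z$.
\end{proof}

Next we compute the correlations of marked critical points. The Kac--Rice formula \cite[Theorems 6.2--6.4]{AW} concerns a smooth Gaussian field $Y$ between spaces of equal dimension, with nondegenerate one-point laws. It states that the expected weighted number of zeros of $Y$ has density
\[
\EE\big[\text{weight}\cdot|\det dY(x)|\;\big|\;Y(x)=0\big]\cdot\big(\text{density of $Y(x)$ at $0$}\big).
\]
The weight may be any bounded nonnegative lower semicontinuous function of the point and of a jointly Gaussian continuous field.

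\begin{prop}\label{p:KR}
Let $k\geq1$ and $\Lambda\geq1$. Let $\phi:\cM\to[0,1]$ be continuous and supported in a compact set $K$. Consider the measure on $X^k$ given by
\[
A\mapsto\EE\sum\phi(m(x_1))\cdots\phi(m(x_k)),
\]
where the sum is over the $k$-tuples in $A$ of distinct points of $\cC_\Lambda(s)$. For large $p$, it has a density $p^{k(n-2)}\rho$ with respect to $dv_X^{\otimes k}$. We have $\rho\leq C(k,K,\Lambda)$ and
\[
-\frac{C(k,K)}{\Lambda}-o(1)\leq\rho(x_1,\dots,x_k)-\prod_{i=1}^k\mu_{p,x_i}(\phi)\leq o(1).
\]
Here $o(1)$ tends to zero when $p$ and all the distances $d(x_i,x_j)$, $i\neq j$, tend to infinity.
\end{prop}

\begin{proof}
By Lemma~\ref{l:model}(a), only tuples with mutual distances at least $c=c(K,\Lambda)$ contribute. For these, the covariance of
\[
\zeta=\big(s(x_i),\partial s(x_i)\big)_{i\leq k}
\]
is bounded below. Indeed, any sequence of such tuples has a subsequence along which each mutual distance either converges or tends to infinity. The limiting covariance is then block diagonal. Each block is the covariance of the values $f,\nabla_jf$ at finitely many distinct points of $\C^n$. It is nondegenerate, because the $1$-jets of a holomorphic polynomial at distinct points can be prescribed arbitrarily.

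Let $\varpi$ be the density of $\zeta$, and let $D_i$ be the absolute value of the real Jacobian of $(\nabla_js)_j$ at $x_i$. Apply the Kac--Rice formula to $Y=(\partial s(x_i))_i$, and condition further on $s(x_i)=t^2\eta_i$. This substitution gives a factor $t^{4k}$, and the passage to $dv_X$ gives $t^{-2nk}$. Since $t^{4-2n}=(\pi p)^{n-2}$, we obtain
\[
\rho=\pi^{k(n-2)}\int_{\C^k}\EE\Big[\prod_i\phi(m(x_i))\,1_{\{M_1(x_i)<\Lambda\}}D_i\;\Big|\;\zeta=\zeta_\eta\Big]\varpi(\zeta_\eta)\,d\eta ,
\]
where $\zeta_\eta=(t^2\eta_i,0)_{i\leq k}$. Only bounded $\eta$ contribute. By \eqref{e:diff}, $D_i=|\det Q(x_i)|^2+O(t)$ wherever the integrand is nonzero. This proves the bound for $\rho$, and allows us to replace $D_i$ by $|\det Q(x_i)|^2$.

Now let the mutual distances tend to infinity. Then the covariance of $\zeta$ tends to the identity, and $\varpi(\zeta_\eta)\to\pi^{-k(n+1)}$. By \eqref{e:regr}, the conditional expectation of $M_1(x_i)$ is bounded independently of $\Lambda$. So removing the indicator functions increases the integral by at most $C(k,K)/\Lambda$. Finally, the conditional law of $((Q,b)(x_i))_i$ is Gaussian, with mean $O(t^2)$. Its covariance differs by $o(1)$ from that of $\gamma_{p,x_1}\otimes\dots\otimes\gamma_{p,x_k}$. This gives the result.
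\end{proof}

\section{Localization and proofs of the main results}\label{s:proofs}

Theorems~\ref{t:main} and~\ref{t:general} will be deduced from the following formula.

\begin{thm}\label{t:formula}
For every approximately holomorphic ensemble,
\[
-p^{2-n}\log\PP\{s\text{ is symplectic}\}=I_p+o(1),\qquad I_p=\int_X\mu_{p,x}(\cB)\,dv_X(x).
\]
\end{thm}

\begin{proof}
For large $p$, the laws $\gamma_{p,x}$ lie in a compact subset of $\Gamma$. So $I_p$ is bounded, by Lemma~\ref{l:mu}.

\emph{Step 1: truncation.} Put $R=t^{-1/(2n)}$. Multiply $\Psi_p(x,y)$ by a smooth cut-off function of $d(x,y)/R$, equal to $1$ for $d\leq R/2$ and to $0$ for $d\geq R$. Let $\tilde s$ be the section obtained from the new kernel and the same white noise.

By Definition~\ref{d:ens}(i), the two kernels differ by $O(t^\infty)$, with all derivatives in $x$. Hence $\tilde s$ is also an approximately holomorphic ensemble, and its integral $I_p$ differs from that of $s$ by $o(1)$. By the Sobolev embedding theorem, $\EE\|s-\tilde s\|_{C^1}=O(t^\infty)$. The Gaussian concentration inequality then gives, for large $p$,
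\begin{equation}\label{e:close}
\PP\{s\text{ is not close to }\tilde s\}\leq e^{-p^n}.
\end{equation}
This is negligible compared with $e^{-Cp^{n-2}}$ for any $C$. In the rest of the proof, marks, exceptional balls, $\mu_{p,x}$ and $I_p$ refer to $\tilde s$. The restriction of $\tilde s$ to an open set depends only on the white noise in the $R$-neighborhood of that set.

Partition $X$ into the Voronoi cells $X_i$ of a maximal $R^2$-separated set. Since $tR^2\to0$, the metric is asymptotically Euclidean on the scale $R^2$. So the $3R$-neighborhood of each cell meets a bounded number of cells. Let $X_i'$ be the set of points of $X_i$ at distance more than $3R$ from all other cells. The $X_i'$ fill all but $o(1)$ of the volume of $X$. Moreover,
\begin{equation}\label{e:small}
p^{n-2}\int_{X_i}dv_X\leq Ct^4R^{4n}=Ct^2 .
\end{equation}

Fix $\delta\in(0,1)$. In the next two steps, the constants in $O(\delta)$ do not depend on $\delta$.

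\emph{Step 2: the upper bound for the probability.} By Lemma~\ref{l:mu} and Dini's theorem, there is a continuous function $\phi:\cM\to[0,1]$, with compact support in $\cB^\circ$, such that $\mu_{p,x}(\phi)\geq\mu_{p,x}(\cB)-\delta$ for all $x$ and all large $p$. Choose $\Lambda$ so that the error $C(1,K)/\Lambda$ in Proposition~\ref{p:KR}, with $K=\operatorname{supp}\phi$, is less than $\delta$.

Let $E_i'$ be the event that $\phi(m(x))>0$ for some $x\in\cC_\Lambda(\tilde s)\cap X_i'$. These events depend on the white noise in disjoint sets, so they are independent. For finitely many numbers $\phi_j\in[0,1]$,
\[
1\geq1-\prod_j(1-\phi_j)\geq\sum_j\phi_j-\sum_{j\neq l}\phi_j\phi_l .
\]
Apply this to the numbers $\phi(m(x))$, $x\in\cC_\Lambda(\tilde s)\cap X_i'$. Proposition~\ref{p:KR} with $k=1,2$, together with \eqref{e:small}, gives
\[
\PP(E_i')\geq p^{n-2}\int_{X_i'}\big(\mu_{p,x}(\cB)-2\delta-o(1)\big)\,dv_X .
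\]
By Lemma~\ref{l:model}(c), if $s$ is symplectic and close to $\tilde s$, then no $E'_i$ occurs. Therefore
\begin{align*}
\PP\{s\text{ is symplectic}\}&\leq\prod_i(1-\PP(E_i'))+e^{-p^n}\\
&\leq\exp\big(-p^{n-2}(I_p-O(\delta))\big)+e^{-p^n}.
\end{align*}

\emph{Step 3: the lower bound for the probability.} Now choose $\Lambda$ so that $\varepsilon(\Lambda)<\delta$ in Lemma~\ref{l:exc}. By Dini's theorem again, there is a compactly supported continuous function $\phi:\cM\to[0,1]$, equal to $1$ on a neighborhood $U$ of $\cB\cap K_\Lambda$, such that $\mu_{p,x}(\phi)\leq\mu_{p,x}(\cB)+\delta$ for all $x$ and all large $p$.

Let $E_i$ be the event that some ball with center in $X_i$ is $\Lambda$-exceptional, or that some point of $\cC_\Lambda(\tilde s)\cap X_i$ has its mark in $U$. By Lemma~\ref{l:exc}, Proposition~\ref{p:KR} with $k=1$, and \eqref{e:small},
\[
\sum_i\PP(E_i)\leq p^{n-2}(I_p+O(\delta)),\qquad\max_i\PP(E_i)\to0 .
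\]
Write $j\sim i$ if $j\neq i$ and the distance between $X_i$ and $X_j$ is less than $3R$. The degrees of this graph are bounded. Each $E_i$ is independent of the family of all other $E_j$ with $j\not\sim i$.

In this situation the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} states the following. If numbers $u_i\in[0,1)$ satisfy
\[
\PP(E_i)\leq u_i\prod_{j\sim i}(1-u_j)\quad\text{for all }i,
\]
then the probability that no $E_i$ occurs is at least $\prod_i(1-u_i)$. For large $p$, we may take $u_i=(1+\delta)\PP(E_i)$.

If no $E_i$ occurs and $s$ is close to $\tilde s$, then $s$ is symplectic, by Lemma~\ref{l:model}(d). Using \eqref{e:close}, we get
\[
\PP\{s\text{ is symplectic}\}\geq\exp\big(-p^{n-2}(I_p+O(\delta))\big)-e^{-p^n}.
\]
Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For the ensemble $\cH_p$, the laws $\gamma_{p,x}$ tend to $\gamma_x$ uniformly. By Lemma~\ref{l:mu}, $I_p\to\int_X\nu\,dv_X$, and Theorem~\ref{t:formula} gives the limit. The bounds for $\nu$ follow from Lemma~\ref{l:mu} and the identity $\EE|\beta_x(Q)|^2=\frac13|N(x)|^2$ of Lemma~\ref{l:average}.

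If $n=2$, then $N$ is given by the vector $(N^1_{12},N^2_{12})\in\C^2$. Changes of frame in $SU(2)$ act transitively on each sphere in this space. Since $\nu$ is invariant and homogeneous of degree four in $N$, it is a constant multiple of $|N|^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
We have already seen that $I_p$ is bounded. Put $S_p(x)=\EE_{\gamma_{p,x}}|b|^2$. By Lemma~\ref{l:mu} and compactness,
\[
I_p\geq9c_n\int_XS_p^2\,dv_X-o(1).
\]
The Cauchy--Schwarz inequality gives $|G_p|\leq3^{-1/2}|N|S_p^{1/2}+o(1)$. Apply Lemma~\ref{l:average} with $\psi=|N|^2$, and then H\"older's inequality:
\[
\frac13\int_X|N|^4dv_X\leq3^{-1/2}\Big(\int_X|N|^4dv_X\Big)^{3/4}\liminf_{p\to\infty}\Big(\int_XS_p^2\,dv_X\Big)^{1/4}.
\]
Hence $\liminf\int_XS_p^2\,dv_X\geq\frac19\int_X|N|^4dv_X$. It remains to apply Theorem~\ref{t:formula}.
\end{proof}

\section{Symplectic four-manifolds}\label{s:four}

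In this section $n=2$ and $s$ is the ensemble $\cH_p$. We begin with the topology of the local model.

Let $\Sigma\subset\cM$ be the set of $m$ for which $0$ is a critical value of $F_m$. It is closed, since $|Qw|=|b|$ at every critical point. By Sard's theorem, its slices with fixed $(Q,b)$ have area zero.

For large $|w|$, the function $F_m$ is a small perturbation of $\frac12Qw\cdot w$. The zero set of the latter is a cone, smooth away from the origin. So $F_m^{-1}(0)$ is transverse to all large spheres, locally uniformly in $m$. It follows that $\chi(F_m^{-1}(0))$ is locally constant on $\cM\setminus\Sigma$. Let $\cT\subset\cM\setminus\Sigma$ be the open set on which it is nonzero, and put $q=Q^{-1}\bar b\cdot\bar b$.

\begin{lem}\label{l:top}
On $\cT$ we have $\chi(F_m^{-1}(0))=-2$ and $|\eta|\leq\frac32|q|$. Moreover,
\[
\mu_{\gamma_x}(\cT)=\frac{50}{81\pi^2}|N(x)|^4 .
\]
\end{lem}

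\begin{proof}
Suppose first that $q\neq0$. There are complex linear coordinates $u_1,u_2$ such that
\[
Qw\cdot w=u_1^2+u_2^2,\qquad\bar b\cdot w=\lambda u_1,\qquad\lambda^2=q .
\]
Choose $c\neq0$ with $c^2=\bar\lambda\bar c$. Then $|c|^2=|q|$. Put $u_1=cv$ and $u_2=cu$. We get
\[
c^{-2}F_m=c^{-2}\eta+H(v)+\tfrac12u^2,\qquad H(v)=\tfrac12v^2+\bar v .
\]
The map $H:\C\to\C$ is proper and has degree two. It reverses orientation for $|v|<1$ and preserves it for $|v|>1$. It sends the unit circle to a deltoid, traversed clockwise. This Jordan curve encloses area $\pi/2$ and lies in the disk of radius $3/2$. Counting degrees, we see that points inside the deltoid have four preimages and points outside have two.

We have $m\in\Sigma$ exactly when $-c^{-2}\eta$ lies on the deltoid. Otherwise $F_m^{-1}(0)$ is a double cover of the $v$-plane, branched at the preimages of $-c^{-2}\eta$. Its Euler characteristic is $-2$ if this point is inside the deltoid, and $0$ if it is outside.

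This proves the first assertion for $q\neq0$. The case $q=0$ follows by density. We also see that the slice of $\cT$ has area $\frac\pi2|q|^2$. Thus
\[
\mu_{\gamma_x}(\cT)=\frac1{2\pi^2}\,\EE|q\det Q|^2,\qquad b=\beta_x(Q).
\]

Choose the frame so that $N^1_{12}=|N|$ and $N^2_{12}=0$. Write $A=Q_{11}$, $B=Q_{12}$ and $D=Q_{22}$. Then $b=\frac13|N|(B,-A)$, and
\[
q\det Q=\tfrac19|N|^2\left(D\bar B^2+(2|B|^2+|A|^2)\bar A\right).
\]
The variables $A,B,D$ are independent, with variances $2,1,2$. So the mean square of the expression in parentheses is
\begin{multline*}
\EE|D|^2\,\EE|B|^4+4\,\EE|B|^4\,\EE|A|^2+4\,\EE|B|^2\,\EE|A|^4+\EE|A|^6\\
=4+16+32+48=100 .
\end{multline*}
This gives the stated value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:four}]
Let $\mu=\int_X\mu_{\gamma_x}dv_X(x)$, considered on invariant subsets of $\cM$. We have $\mu(\Sigma)=0$ and $\partial\cT\subset\Sigma$. By Lemma~\ref{l:top}, $\mu(\cT)$ is the mean in the statement.

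Fix $\delta>0$. The cover of $X$ consists of $O(t^{-4})$ balls. So, by Lemma~\ref{l:exc}, we can choose $\Lambda_0$ such that, for large $p$, a $\Lambda_0$-exceptional ball exists with probability less than $\delta$. Choose a compact set $K\supset K_{\Lambda_0}$ with $\mu(\partial K)=0$ and $\mu(\cT\setminus K)<\delta$. For $\Lambda\geq\Lambda_0$, put
\[
h_{p,\Lambda}=\#\{x\in\cC_\Lambda(s):m(x)\in\cT\cap K\}.
\]

\emph{Step 1: the law of $h_{p,\Lambda}$.} Since $n=2$, the factor $p^{k(n-2)}$ in Proposition~\ref{p:KR} equals $1$. The tuples with some mutual distance less than $t^{-1/2}$ form a set of $dv_X^{\otimes k}$-measure $o(1)$. Approximate the indicator function of $\cT\cap K$ from above and below by continuous functions. We find that the $k$th factorial moment of $h_{p,\Lambda}$ differs from $\mu(\cT\cap K)^k$ by at most $C_k/\Lambda+o(1)$, where $C_k$ does not depend on $\Lambda$.

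Fix an integer $j\geq0$. The Bonferroni inequalities enclose $\PP\{h_{p,\Lambda}=j\}$ between finite alternating sums of factorial moments. So we can fix $\Lambda$ so large that, for all large $p$, this probability is within $\delta$ of the probability that a Poisson variable with mean $\mu(\cT\cap K)$ equals $j$.

\emph{Step 2: comparison with $h_p$.} The compact set $\Sigma\cap K$ has $\mu$-measure zero. By Proposition~\ref{p:KR}, it has an open neighborhood $U$ such that, for large $p$, the probability that some point of $\cC_\Lambda(s)$ has its mark in $U$ is less than $\delta$. Assume that there is no such point and no $\Lambda_0$-exceptional ball. We claim that then $h_p=h_{p,\Lambda}$, provided that $p$ is large.

Choose $\eta_0>0$ so large that $m^+=(\eta+\eta_0,Q,b)$ lies outside $\cB\cup\cT$ for all $m=(\eta,Q,b)\in K$. Note that $\Sigma\subset\cB$. Let $\theta$ be a smooth function on $\C^2$, equal to $1$ for $|w|\leq1/2$ and supported in $|w|<1$. Put
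\[
F'_m(w)=F_m(w)+\eta_0\theta(w/W).
\]
Take $W>W_{\Lambda_0}$ so large that the following holds for all $m\in K$: in the region $|w|\geq W/2$, both $F_m$ and $F'_m$ satisfy $|\db|<|\partial|$, and their zero sets are transverse to the spheres centered at $0$. Then $F'_m$ has no bad zeros, because it coincides with $F_{m^+}$ for $|w|\leq W/2$. Its zero set in $|w|\leq W$ has Euler characteristic $\chi(F_{m^+}^{-1}(0))=0$.

For each $x\in\cC_\Lambda(s)$ with $m(x)\in K$, add to $s$ the section $t^2\eta_0\theta(z/(tW))$, written in normal coordinates at $x$. Denote the result by $s'$. By Lemma~\ref{l:model}(a), the balls $B(x,tW)$ are disjoint. In each of them, the rescaled sections $s$ and $s'$ are within $O(t)$ of $F_{m(x)}$ and $F'_{m(x)}$ in the $C^1$ norm.

By Lemma~\ref{l:model}(b), $s$ has no bad zeros outside these balls. Hence $s'$ is symplectic, and the adjunction formula gives
\[
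\chi(Z_{s'})=p\,c_1(X)\cdot[\omega]-p^2[\omega]^2 .
\]
The surfaces $Z_s$ and $Z_{s'}$ agree outside the balls and meet the boundary spheres in circles. The marks lie in the compact set $K\setminus U$, which is disjoint from $\Sigma$. So in each ball the two surfaces are diffeomorphic to their models. By Lemma~\ref{l:top}, the part of $Z_s$ in $B(x,tW)$ has Euler characteristic $-2$ if $m(x)\in\cT$, and $0$ otherwise. The part of $Z_{s'}$ has Euler characteristic $0$. Therefore
\[
\chi(Z_s)=\chi(Z_{s'})-2h_{p,\Lambda},
\]
which proves the claim.

Thus $\PP\{h_p\neq h_{p,\Lambda}\}<2\delta$ for large $p$. Combining this with Step~1 and letting $\delta\to0$, we conclude that
\[
\lim_{p\to\infty}\PP\{h_p=j\}=e^{-\mu(\cT)}\frac{\mu(\cT)^j}{j!}
\]
for every $j\geq0$.
\end{proof}

\end{document}
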